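\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\Nik}{\mathcal{N}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\dF}{d_{\mathcal{F}}}
\newcommand{\Fto}{\stackrel{\mathcal{F}}{\longrightarrow}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
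\newcommand{\stsys}{\operatorname{stsys}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Intrinsic Flat Almost Rigidity]{Intrinsic Flat Almost Rigidity of the Burago--Ivanov Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burago and Ivanov proved that volume grows at least as fast in the universal cover of a Riemannian $n$-torus as in Euclidean space, and that equality forces the torus to be flat. Gromov asked what happens when the growth is only close to Euclidean. Thin wells rule out an answer in the Gromov--Hausdorff sense, and the intrinsic flat distance was proposed in its place.

Here the question is answered in every dimension, with no hypothesis on curvature and with no region removed from the manifold. Tori of bounded volume whose asymptotic volume ratios tend to $1$ subconverge in the intrinsic flat sense to a flat torus or, when they collapse, to the zero space. A torus of diameter at most $1$ with ratio at most $1+\eps$ lies within intrinsic flat distance $C_n\eps^{2/(n+1)}$ of a flat torus, up to a logarithmic factor when $n=2$. The exponent is optimal for every $n\ge 2$. The estimate extends to all closed oriented aspherical manifolds.
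\end{abstract}

\maketitle

\section{Introduction}

A rigidity theorem identifies the manifolds for which a geometric inequality is an equality. One then wants to know whether near equality forces a manifold to be near one of these models, and in which sense. Let $M$ be a Riemannian manifold homeomorphic to the torus of dimension $n\ge2$, and let $B(o,R)$ be a ball in its universal cover. The asymptotic volume ratio of $M$ is
\be\label{Omega}
\Omega(M)=\lim_{R\to\infty}\frac{\vol(B(o,R))}{\omega_nR^n},
\ee
where $\omega_n$ is the volume of the Euclidean unit ball. Following work of Babenko \cite{Bab}, Burago and Ivanov proved that $\Omega(M)\ge1$, with equality only if $M$ is flat \cite{BI}.

Gromov raised the corresponding almost rigidity question in \cite{Gr-Hilbert}. It is taken up here in the form recorded by Sormani \cite{Sor}: what are the intrinsic flat limits of tori $M_j$ with $\Omega(M_j)\to1$? It is the first of the applications which she proposed for her Arzela--Ascoli theorems. The Gromov--Hausdorff distance is too strong for this question, because deep thin wells may be added to a flat torus at almost no cost in $\Omega$. Such wells are negligible for the intrinsic flat distance $\dF$ of Sormani and Wenger \cite{SW}.

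Theorem~\ref{limits} answers the question. Suppose that $\Omega(M_j)\to1$ and $\vol(M_j)\le V_0$. If the stable systoles stay away from zero, then a subsequence converges in the intrinsic flat sense to a flat torus and the volumes converge as well. If the stable systoles tend to zero, then $M_j$ converges to the $\mathbf 0$ space. Nothing is assumed about curvature or diameter.

Theorem~\ref{main} is the quantitative result behind this. It states that if $\Omega(M)\le1+\eps$ with $0<\eps\le1/2$, then there is a flat torus $\T$ such that
\be\label{intro-main}
\dF(M,\T)\le C_n\,\alpha(\eps)\,\bigl(1+\diam(M)\bigr)\vol(M),
\ee
where $C_n$ depends only on the dimension and
\be\label{alpha}
\alpha(\eps)=\begin{cases}\eps^{2/(n+1)}& n\ge3,\\ \eps^{2/3}\log^2(1/\eps)& n=2.\end{cases}
\ee
Example~\ref{sharp} shows that the exponent $2/(n+1)$ cannot be improved in any dimension. Whether the logarithm is needed when $n=2$ is left open. Both theorems hold for every closed manifold with a degree one map to the torus.

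Theorem~\ref{aspherical} extends (\ref{intro-main}) to all closed oriented aspherical manifolds, with a flat manifold in place of $\T$. Theorem~\ref{one-ball} shows that, for noncollapsed tori, it is enough to bound the volume of a single large ball.

The closest earlier result is Song's stability theorem for the volume entropy of hyperbolic manifolds \cite{Song}. It also needs no curvature bound, and it gives convergence, without a rate, after small regions are removed. The convergence theorem of Allen, Perales and Sormani \cite{APS} and the Lipschitz-volume rigidity theorems of \cite{BCS}, \cite{DP} and \cite{Zust} begin with a map which does not increase distances. No such map is given here, since $M$ may contain shortcuts. Stability theorems for tori under curvature bounds are found in \cite{HKMPR} and its references. Marques, Neves and Sun recently proved that flat tori are determined by their stable norms among smoothly nearby metrics \cite{MNS}.

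The proof starts from the map $F:M\to\T$ which Burago and Ivanov build out of finitely many Busemann type functions. The main observation is that the whole family of these functions, one for each direction $\xi$, solves a linear transport equation on $\T$,
\be\label{intro-transport}
\xi\cdot\nabla W_\xi=Q(\xi,\xi)-e_\xi ,
\ee
with an error $e_\xi$ of size $\eps$ in $L^1$ [Proposition~\ref{defect}]. The tensor $Q$ measures the difference between the two metrics and does not depend on $\xi$. Distances in $M$ are then shown to be flat distances corrected by line integrals of $Q$ [Proposition~\ref{line}]. These line integrals are estimated in Proposition~\ref{averaging} by combining the velocity averaging method of kinetic theory \cite{GLPS} \cite{DLM} with C\'ordoba's argument on overlapping tubes \cite{Cor}. The outcome is a bound on the distortion of distances [Theorem~\ref{distortion}], which Lemma~\ref{filling} turns into a filling.

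\section{Background}

This section collects the known results which are used and fixes the notation. Manifolds are smooth, connected and oriented, and $n\ge2$. The notations $a\lesssim b$, $O(b)$ and $C$ involve constants depending only on $n$, unless more is indicated. The invariant probability measure on the unit sphere $\Sph$ is denoted $\sigma$.

\subsection{A Review of the Intrinsic Flat Distance}

Currents are those of Ambrosio and Kirchheim \cite{AK}. An $n$ dimensional current $A$ on a complete metric space acts on tuples of Lipschitz functions, the first of them bounded, and
\be\label{mass}
|A(f,\pi_1,\dots,\pi_n)|\le\mass(A)\,\sup|f|\,\prod_i\Lip(\pi_i).
\ee
The boundary is defined by $\partial B(f,\pi_1,\dots,\pi_n)=B(1,f,\pi_1,\dots,\pi_n)$. Integration over a compact Riemannian manifold $M$ is an integral current $\cur{M}$ of mass $\vol(M)$.

\begin{defn}[Sormani--Wenger \cite{SW}]
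The intrinsic flat distance $\dF(M,N)$ is the infimum of $\mass(A)+\mass(B)$ over all distance preserving embeddings of $M$ and $N$ into a complete metric space $Z$ and all integral currents $A$ and $B$ in $Z$ such that $\cur{M}-\cur{N}=A+\partial B$. The distance to the $\mathbf 0$ space is defined by replacing $\cur{N}$ with $0$.
\end{defn}

The following inequality is needed only for collapsing sequences.

\begin{thm}[Gromov \cite{Gr-Filling}, Wenger \cite{Wen}]\label{isop}
In a Banach space, every integral cycle $A$ of dimension $k\ge1$ is the boundary of an integral current of mass at most $C_k\mass(A)^{(k+1)/k}$.
\end{thm}

\subsection{Review of the Stable Norm}

\begin{defn}
A generalized torus is a closed Riemannian $n$-manifold $M$ together with a continuous map of degree one onto $\R^n/\Z^n$. The induced $\Z^n$ cover is denoted $\hat M$, and $\Omega(M)$ is defined by (\ref{Omega}) using balls in $\hat M$.
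\end{defn}

The cover $\hat M$ is connected, and it is the universal cover when $M$ is homeomorphic to a torus. Write $\hat d$ for its distance and $x\mapsto x+k$ for the deck transformations. The stable norm $\|k\|=\lim_{j\to\infty}\hat d(o,o+jk)/j$ extends to a norm on $\R^n$. One has $\hat d(o,o+k)\ge\|k\|$, and the ratio of the two sides tends to $1$ as $k\to\infty$ \cite[Section 8.5]{BBI}. The stable systole is $\stsys(M)=\min_{k\ne0}\|k\|$.

Let $K$ be the unit ball of the stable norm. Change linear coordinates, keeping the orientation, so that the unique ellipsoid of largest volume in $K$ becomes the Euclidean unit ball. Then $\Z^n$ becomes a lattice $\Lambda$. The flat torus
\[
\T=\R^n/\Lambda
\]
is called the \emph{John torus} of $M$. Counting lattice points gives
\be\label{product}
\Omega(M)=\frac{\vol(M)}{\vol(\T)}\cdot\frac{\vol(K)}{\omega_n}.
\ee
For $\xi\in\Sph$ put $h(\xi)=\max_{v\in K}\xi\cdot v$. By John's theorem \cite{John}, $1\le h\le\sqrt n$, and there are finitely many $\xi_i\in\Sph$ and $c_i>0$ such that
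\be\label{John}
h(\xi_i)=1,\qquad\sum_ic_i\,\xi_i\otimes\xi_i=I,\qquad\sum_ic_i=n.
\ee

\subsection{Review of the Burago--Ivanov Map}

The construction recalled here is that of \cite{BI}. For $\xi\in\Sph$ and $x\in\hat M$ let
\[
u_\xi(x)=\inf_{k\in\Lambda}\bigl(h(\xi)\,\hat d(x,o+k)+\xi\cdot k\bigr).
\]
This is finite because $\xi\cdot k\ge-h(\xi)\hat d(o,o+k)$. It is a Borel function of $(\xi,x)$, and
\be\label{u}
\Lip(u_\xi)\le h(\xi),\qquad u_\xi(x+k)=u_\xi(x)+\xi\cdot k.
\ee

\begin{defn}\label{BImap}
A Burago--Ivanov map is a Lipschitz map $F:M\to\T$ with a lift $\hat F:\hat M\to\R^n$ satisfying $\hat F(x+k)=\hat F(x)+k$, such that the Hilbert--Schmidt norm of $dF$ is at most $\sqrt n$ almost everywhere.
\end{defn}

One such map is given by $\hat F=\sum c_iu_{\xi_i}\xi_i$, since (\ref{John}) implies $|\sum c_it_i\xi_i|^2\le\sum c_it_i^2$ for all real $t_i$. Any Burago--Ivanov map has a proper lift and is homotopic to the given map, so it has degree one. Its Jacobian $J=\det dF$ has $|J|\le1$ by the inequality of arithmetic and geometric means. Thus $\vol(\T)=\int_MJ\le\vol(M)$, and both factors in (\ref{product}) are at least $1$. Also $\diam(\T)\le\sqrt n\diam(M)$.

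For a function on $M$ write $\Av(f)=\vol(\T)^{-1}\int_Mf$. If $\Omega(M)\le1+\eps$, then
\be\label{deficit}
\Av(1-J)=\frac{\vol(M)}{\vol(\T)}-1\le\eps\qquad\textrm{and}\qquad\int(h-1)\,d\sigma\le\eps.
\ee
For the second inequality, note that $\omega_n\int h\,d\sigma$ is the mixed volume of $K$ with $n-1$ copies of the unit ball. As $K$ contains the unit ball, monotonicity of mixed volumes \cite[Section 5.1]{Sch} bounds it by $\vol(K)\le(1+\eps)\omega_n$.

\subsection{Averages on Flat Tori}\label{subsect-flat}

Suppose $\diam(\T)=1$. Functions on $\T$ are identified with periodic functions on $\R^n$, and $\|f\|_p$ is the $L^p$ norm for the \emph{probability} measure on $\T$. For $0\le f\in L^1(\T)$ one has
\be\label{periodic}
\Bigl\|\int_{B(\cdot,\rho)}f\,\Bigr\|_1=\omega_n\rho^n\|f\|_1,\quad
\int_{B(z,\rho)}f\le\omega_n(\rho+2)^n\|f\|_1,\quad
\omega_n\|f\|_1\le\int_{B(z,3)}f.
\ee
The first is Fubini's theorem, and the others hold because the Voronoi cells of $\Lambda$ have diameter at most $2$. The same is true of periodic measures.

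The frequencies of $\T$ are the $m\in\R^n$ with $m\cdot\Lambda\subset2\pi\Z$. If $m\ne0$, then $\Lambda$ lies on parallel hyperplanes $2\pi/|m|$ apart, so $|m|\ge\pi$. Hence for $q\ge1$ at most $Cq^n$ frequencies have $|m|\le2q$. The estimates below use no other information about $\Lambda$, and this is why they are unaffected by collapse.

\section{Distortion and Intrinsic Flat Distance}

In this section it is shown that a map whose distortion is small on average produces a small filling.

\begin{lem}\label{filling}
Let $\Phi:M\to N$ be a map of degree one between closed Riemannian $n$-manifolds with $\Lip(\Phi)\le L$. Suppose $\theta:M\to[0,\infty]$ is measurable and
\be\label{theta}
|d_M(x,y)-d_N(\Phi(x),\Phi(y))|\le\theta(x)+\theta(y)\qquad\forall x,y\in M.
\ee
Then $\dF(M,N)\le C(n,L)\int_M\min(\theta,1)$.
\end{lem}

\begin{proof}
Constants here may depend on $L$. If $\theta\equiv\infty$, use $\dF(M,N)\le\vol(M)+\vol(N)\le(1+L^n)\vol(M)$. Otherwise replace $\theta$ by the smaller function $\inf_z(\theta(z)+(1+L)d_M(\cdot,z))$. This still satisfies (\ref{theta}), whose left side is $(1+L)$-Lipschitz in each variable. Approximating uniformly from above, one may assume that $\theta$ is smooth and positive with $|\nabla\theta|\le L+2$.

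Let $I=\int_M\min(\theta,1)$. Then $\vol\{\theta>1/2\}\le2I$. By the coarea formula and Sard's theorem there is a regular value $\tau\in(1/2,1)$ such that $U=\{\theta\le\tau\}$ satisfies
\be\label{U}
\int_U\theta+\vol(M\setminus U)+\vol_{n-1}(\partial U)\le CI.
\ee
For $x\in M$ and $p\in N$ define
\[
d(x,p)=\inf_{z\in M}\bigl(d_M(x,z)+\theta(z)+d_N(\Phi(z),p)\bigr).
\]
By (\ref{theta}) this extends $d_M$ and $d_N$ to a metric on $M\sqcup N$, with $d(x,\Phi(x))\le\theta(x)$. Embed $M\sqcup N$ isometrically in $\ell^\infty$ and let $H(t,x)=(1-t)x+t\Phi(x)$. Since $\Phi$ has degree one, $\Phi_\#\cur{M}=\cur{N}$, and so
\[
\cur{N}-\cur{M}=\Phi_\#\cur{M\setminus U}-\cur{M\setminus U}+H_\#\cur{[0,1]\times\partial U}+\partial H_\#\cur{[0,1]\times U}.
\]
If $\pi$ is $1$-Lipschitz on $\ell^\infty$, then $|\partial_t(\pi\circ H)|\le\theta(x)$ and $|\nabla_x(\pi\circ H)|\le1+L$. Therefore $H_\#\cur{[0,1]\times U}$ has mass at most $C\int_U\theta$, and $H_\#\cur{[0,1]\times\partial U}$ has mass at most $C\vol_{n-1}(\partial U)$. Now apply (\ref{U}).
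\end{proof}

\section{The Defect of the Burago--Ivanov Map}\label{sect-defect}

In this section and the next, $M$ is a generalized torus with $\Omega(M)\le1+\eps$, where $0<\eps\le1/2$. It is scaled so that $\diam(\T)=1$, and $F$ is any Burago--Ivanov map. The goal of this section is the pointwise form of (\ref{intro-transport}).

The adjugate $\adj(dF_x):\R^n\to T_xM$ is the polynomial in $dF_x$ which equals $J\,dF_x^{-1}$ when $J\ne0$. For $v\in\R^n$ define a vector field $X_v$ on $M$, and a function $S$ from $M$ to the symmetric $n\times n$ matrices, by
\[
X_v=\adj(dF)\,v,\qquad S(v,v)=\tfrac12\bigl(|X_v|^2-|v|^2\bigr).
\]
Then $|X_v|\lesssim|v|$ and $|S|\lesssim1$. If $Y$ is a smooth vector field on $\R^n$, the pullback by $\hat F$ of $\iota_Y\,dy$ is the contraction of the volume form with $X_{Y\circ\hat F}$. Stokes' theorem, which passes to Lipschitz maps by approximation, gives
\be\label{Stokes}
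\int_{\hat M}df(X_{Y\circ\hat F})=-\int_{\hat M}f\,J\,(\dv Y)\circ\hat F
\ee
for Lipschitz $f$ and compactly supported $Y$. The same identity holds on $M$ for vector fields on $\T$. Finally let
\[
w_\xi=u_\xi-\xi\cdot\hat F,
\]
which by (\ref{u}) is a Lipschitz function on $M$.

\begin{prop}\label{defect}
There is a measurable function $E_\xi(x)\ge1-J(x)$ on $\Sph\times M$ such that
\be\label{E-small}
\int\Av(E_\xi)\,d\sigma(\xi)\lesssim\eps,
\ee
and such that for each $\xi$, almost everywhere on $M$ and for all $|v|\le2$,
\begin{align}
|S|^2+|\nabla w_\xi|^2&\lesssim E_\xi,\label{Ea}\\
|dw_\xi(X_v)-S(v,v)|&\lesssim E_\xi+|v-\xi|^2,\label{Eb}\\
|X_v|-du_\xi(X_v)&\le C\bigl(E_\xi+|v-\xi|^2\bigr).\label{Ec}
\end{align}
\end{prop}

\begin{proof}
First one checks that almost everywhere
\be\label{algebra}
|S|^2+|\tr S|+|\adj(dF)-dF^{\,t}|^2\lesssim1-J.
\ee
The left side is bounded, so assume $J\ge1/2$. The singular values $s_i$ of $dF$ then lie in a fixed compact subset of $(0,\infty)$. Since $\sum s_i^2\le n$,
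\[
\sum_i(s_i-1)^2\le\sum_i(s_i^2-1-2\log s_i)\le-2\log J\lesssim1-J.
\]
In suitable orthonormal bases, $dF^{\,t}$, $\adj(dF)$ and $S$ are diagonal with entries $s_i$, $t_i=J/s_i$ and $(t_i^2-1)/2$. As $(t_i-1)^2\lesssim1-J$, the first and third terms of (\ref{algebra}) are as claimed. For the second, $(t_i^2-1)/2=\log t_i+O(1-J)$ and $\sum\log t_i=(n-1)\log J$.

Now let
\[
D_\xi=\tfrac12\bigl(h(\xi)^2-|\nabla u_\xi|^2\bigr)+\tfrac12|\nabla u_\xi-X_\xi|^2,
\]
a sum of two nonnegative terms. One has $dw_\xi(X_\xi)=\langle\nabla u_\xi,X_\xi\rangle-J$ and $|X_\xi|^2=1+2S(\xi,\xi)$. Expanding the square in $D_\xi$ gives the identity
\be\label{identity}
dw_\xi(X_\xi)=S(\xi,\xi)+(1-J)+\tfrac12\bigl(h(\xi)^2-1\bigr)-D_\xi.
\ee
The left side has integral zero over $M$, by (\ref{Stokes}) for the constant field $\xi$ on $\T$. Moreover $\int S(\xi,\xi)\,d\sigma=(\tr S)/n$. Integrating (\ref{identity}) in both variables and using (\ref{algebra}) and (\ref{deficit}), one finds $\int\Av(D_\xi)\,d\sigma\lesssim\eps$. So (\ref{E-small}) holds for
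\[
E_\xi=(1-J)+(h(\xi)-1)+D_\xi.
\]

Inequality (\ref{Ea}) follows from (\ref{algebra}) and $\nabla w_\xi=(\nabla u_\xi-X_\xi)+(X_\xi-dF^{\,t}\xi)$. For $v=\xi$, (\ref{Eb}) follows from (\ref{identity}). Passing from $\xi$ to $v$ changes its left side by at most $C(|\nabla w_\xi|+|S|)|v-\xi|$, which is controlled by (\ref{Ea}). Finally $|X_v|\le(1+|X_v|^2)/2$, so
\[
|X_v|-du_\xi(X_v)\le\tfrac12\bigl(1-|\nabla u_\xi|^2\bigr)+\tfrac12|\nabla u_\xi-X_v|^2\le2D_\xi+C|v-\xi|^2.\qedhere
\]
\end{proof}

\section{Distances and Line Integrals}\label{sect-line}

In this section distances in $\hat M$ are expressed through line integrals of a smoothing of $S$ at the scale
\[
r=\eps^{1/(n+1)}.
\]
Fix a smooth $\phi\ge0$ supported in the open unit ball of $\R^n$ with $\int\phi=1$, and let $\phi_\rho=\rho^{-n}\phi(\cdot/\rho)$. For a function $f$ on $\hat M$, or a function lifted from $M$, put
\[
[f]_\rho(z)=\int_{\hat M}f(x)\,\phi_\rho(\hat F(x)-z)\,d\vol(x),\qquad z\in\R^n.
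\]
Since $\hat F$ is proper of degree one, $[J]_\rho=1$. Writing $1=J+(1-J)$ and using (\ref{deficit}) and (\ref{periodic}),
\be\label{preimage}
\vol\bigl(\hat F^{-1}(B(z,r))\bigr)\le\omega_nr^n+C\eps\lesssim r^n.
\ee
For $0\le j\le n$ and $p\in\{1,2\}$, H\"older's inequality and (\ref{preimage}) bound $|r^j\nabla^j[f]_r(z)|^p$ by $Cr^{-n}\int_{\hat F^{-1}(B(z,r))}|f|^p$. So by (\ref{periodic}), for functions on $M$,
\be\label{smoothing}
r^j\,\|\nabla^j[f]_r\|_p\lesssim\Av(|f|^p)^{1/p}.
\ee

Next let the center $z(t)$ and the radius $\rho(t)>0$ move. The function $\psi_t(y)=\phi_{\rho(t)}(y-z(t))$ satisfies $\partial_t\psi_t+\dv(\psi_tY_t)=0$, where $Y_t(y)=z'+(\rho'/\rho)(y-z)$. By (\ref{Stokes}), for every Lipschitz $f$,
\be\label{moving}
\frac{d}{dt}[fJ]_{\rho(t)}(z(t))=\bigl[df(X_{Y_t\circ\hat F})\bigr]_{\rho(t)}(z(t)).
\ee
Note that $|Y_t-z'|\le|\rho'|$ on the support of $\psi_t$.

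\begin{defn}
A point $x\in M$ is good if $F$ is differentiable at $x$, $J(x)>0$, and $x$ is the only preimage of $F(x)$. A point of $\hat M$ is good if it lies over a good point.
\end{defn}

\begin{lem}\label{good}
The points of $M$ which are not good have total volume at most $3\eps\vol(\T)$. If $x\in\hat M$ is good and $f$ is Lipschitz, then $[fJ]_\rho(z)\to f(x)$ whenever $\rho\to0$ and $|z-\hat F(x)|/\rho$ stays bounded.
\end{lem}

\begin{proof}
Let $\kappa(z)\ge1$ be the number of preimages of $z\in\T$. By the area formula $\int_\T\kappa=\int_M|J|\le(1+\eps)\vol(\T)$. So the integral of $J$ over the points which are not good is at most
\[
\int_{\{\kappa\ge2\}}\kappa\le2\int_\T(\kappa-1)\le2\eps\vol(\T),
\]
and the integral of $1-J$ is at most $\eps\vol(\T)$.

A good $x\in\hat M$ is the only preimage of $\hat F(x)$ under the proper map $\hat F$, and $d\hat F_x$ is invertible. So for small $\rho$ the function $J\phi_\rho(\hat F-z)$ is supported in $B(x,c\rho)$, with $c$ independent of $\rho$. It has integral $1$ and bounded $L^1$ norm, which gives the limit.
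\end{proof}

\begin{prop}\label{line}
There is a function $\Theta_1:\T\to[0,\infty]$ with $\|\Theta_1\|_1\lesssim r^2$ and the following property. Let $x,y\in\hat M$ be good points with $\hat F(x)=a$ and $\hat F(y)=b=a+\ell v$, where $|v|=1$ and $0<\ell\le n$. Then
\[
\Bigl|\,\hat d(x,y)-\ell-\int_0^\ell[S(v,v)]_r(a+tv)\,dt\,\Bigr|\le\Theta_1(a)+\Theta_1(b).
\]
\end{prop}

\begin{rmrk}
The upper bound on $\hat d$ is a weak form of the familiar method of lifting a family of nearly parallel segments, as in \cite{Gr-Hilbert}, \cite{APS} and \cite{Song}. The lower bound, which excludes shortcuts, comes from the functions $u_\xi$.
\end{rmrk}

\begin{proof}[Proof of Proposition~\ref{line}]
Put $\bar E_\xi(z,\rho)=\rho^{-n}\int_{\hat F^{-1}(B(z,\rho))}E_\xi$. Since $1\le J+E_\xi$ and $[J]_\rho=1$,
\be\label{local}
[E_\xi+r^2]_\rho(z)\lesssim r^2+\bar E_\xi(z,\rho).
\ee
Define a periodic function by
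\begin{multline*}
G_\xi(z)=\int_{-n}^n\Bigl(\bar E_\xi(z+t\xi,2r|t|)+\bar E_\xi\bigl(z+t\xi,(n+1)r\bigr)\Bigr)dt\\
+\frac1r\int_0^r\bar E_\xi(z,\rho)\,d\rho+h(\xi)-1.
\end{multline*}
By (\ref{periodic}), $\|\bar E_\xi(\cdot,\rho)\|_1=\omega_n\Av(E_\xi)$ for every $\rho$. Hence
\be\label{G-small}
\int\|G_\xi\|_1\,d\sigma\lesssim\eps.
\ee
Fix any $\xi\in\Sph$ with $|\xi-v|\le r$. Let $\mathcal E=r^2+G_\xi(a)+G_\xi(b)$, and let $I$ be the line integral in the statement.

The first claim is that
\be\label{claim1}
\hat d(x,y)\le u_\xi(y)-u_\xi(x)+C\mathcal E.
\ee
Apply (\ref{moving}) to $f=\hat d(x,\cdot)-u_\xi$ with $z(t)=a+tv$ and $\rho(t)=r\min(t,\ell-t)$. Here $|Y_t-v|\le r$, so (\ref{Ec}) gives $df(X_{Y_t\circ\hat F})\le C(E_\xi+r^2)$ on the support of $\psi_t\circ\hat F$. By Lemma~\ref{good} and (\ref{local}),
\[
f(y)-f(x)\le C\int_0^\ell\bigl(r^2+\bar E_\xi(z(t),\rho(t))\bigr)\,dt.
\]
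Since $B(a+tv,rt)\subset B(a+t\xi,2rt)$ and $B(b-tv,rt)\subset B(b-t\xi,2rt)$, the right side is at most $C\mathcal E$. This is (\ref{claim1}).

The second claim is that
\be\label{claim2}
u_\xi(y)-u_\xi(x)=\ell+I+O(\mathcal E).
\ee
Let $W_\xi=[w_\xi J]_r$. By (\ref{Ea}), $|\nabla w_\xi|\lesssim(E_\xi+r^2)/r$. Apply (\ref{moving}) to $w_\xi$ with fixed center $a$ and radius growing from $0$ to $r$. With Lemma~\ref{good} and (\ref{local}) this gives
\[
|W_\xi(a)-w_\xi(x)|\lesssim\frac1r\int_0^r\bigl(r^2+\bar E_\xi(a,\rho)\bigr)\,d\rho\le\mathcal E,
\]
and likewise at $b$ and $y$. Then apply (\ref{moving}) with fixed radius $r$ and center $a+tv$. By (\ref{Eb}) and the inclusion $B(a+tv,r)\subset B(a+t\xi,(n+1)r)$,
\[
W_\xi(b)-W_\xi(a)=\int_0^\ell[dw_\xi(X_v)]_r(a+tv)\,dt=I+O(\mathcal E).
\]
As $\xi\cdot(b-a)=\ell+O(r^2)$, (\ref{claim2}) follows.

The two claims give $\hat d(x,y)\le\ell+I+C\mathcal E$. In the other direction $|\ell+I|\lesssim1$ by (\ref{preimage}), and $h(\xi)-1\le\mathcal E$. So by (\ref{u}) and (\ref{claim2}),
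\[
\hat d(x,y)\ge\frac{u_\xi(y)-u_\xi(x)}{h(\xi)}\ge\ell+I-C\mathcal E.
\]
Now average over the cap $|\xi-v|\le r$, whose measure is at least $r^{n-1}/C$. The proposition holds with
\[
\Theta_1=Cr^2+Cr^{1-n}\int_{\Sph}G_\xi\,d\sigma,
\]
and $\|\Theta_1\|_1\lesssim r^2+r^{1-n}\eps=2r^2$ by (\ref{G-small}).
\end{proof}

\section{Velocity Averaging on a Flat Torus}

This section concerns only a flat torus $\T$ of diameter $1$. For a function or matrix field $H$ on $\R^n$ define
\[
\Nik H(a)=\sup_{|v|=1}\int_0^n|H(a+tv)|\,dt.
\]
Let $\nabla^sV$ denote the symmetric part of the derivative of a vector field $V$.

\begin{prop}\label{averaging}
Let $0<\eps=r^{n+1}\le1/2$. Let $Q$ be a smooth field of symmetric matrices on $\T$, and let $W_\xi$ and $e_\xi$ be smooth functions on $\T$, measurable in $\xi\in\Sph$, such that
\be\label{transport}
Q(\xi,\xi)=\xi\cdot\nabla W_\xi+e_\xi.
\ee
Suppose that for $j=0$ and $j=n$,
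\be\label{hyp}
r^{2j}\|\nabla^jQ\|_2^2+\int\Bigl(r^{2j}\|\nabla^{j+1}W_\xi\|_2^2+r^j\|\nabla^je_\xi\|_1\Bigr)d\sigma\lesssim\eps.
\ee
Then there is a $C^1$ vector field $V$ on $\T$ such that
\be\label{V}
\|V\|_2\lesssim\eps^{1/2},\qquad\|V\|_\infty+\|\nabla V\|_\infty\lesssim r^{1/2},\qquad\|\Nik(Q-\nabla^sV)\|_1\lesssim\alpha(\eps).
\ee
\end{prop}

\begin{rmrk}
The term $\nabla^sV$ is the effect of a change of coordinates, the usual kernel in the integral geometry of tensors \cite{Sha}. The rest of the Fourier coefficient of $Q$ at $m$ is read off from (\ref{transport}) using directions $\xi$ nearly perpendicular to $m$, for which $\xi\cdot\nabla$ is small. This gains a factor $r^{1/2}$ over the $L^2$ bound on $Q$, which is what the optimal exponent requires.
\end{rmrk}

The proof uses a form of C\'ordoba's estimate \cite{Cor}. For $q\ge1$ let $\lambda_q=1$ if $n\ge3$ and $\lambda_q=1+\log q$ if $n=2$.

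\begin{lem}\label{tubes}
Let $q\ge1$. If $\tau\subset\R^n$ is the open $\rho$-neighborhood of a segment of length at most $n$, and $\rho\le n/q$, then
\be\label{tube}
\int_{\R^n}\Nik\One_\tau\lesssim\lambda_q/q.
\ee
If $H$ is a trigonometric polynomial on $\T$ with frequencies $|m|\le2q$, then
\be\label{Cordoba}
\|\Nik H\|_1\lesssim(\lambda_qq^{n-2})^{1/2}\|H\|_2.
\ee
\end{lem}

\begin{proof}
One may take $\rho=n/q$. Let $a$ be at distance $s\ge2\rho$ from the line containing the segment. If $a+[0,n]v$ meets $\tau$, then the component of $v$ normal to this line has length at least $s/(2n)$, so the time spent in $\tau$ is at most $4n\rho/s$. Thus $\Nik\One_\tau(a)\lesssim\rho/(\rho+s)$ for every $s\ge0$. As $\Nik\One_\tau$ vanishes outside a ball of radius $3n$, its integral is at most
\[
C\int_0^{3n}\frac{\rho\,s^{n-2}}{\rho+s}\,ds\lesssim\lambda_q/q.
\]

For (\ref{Cordoba}) let $g=\sum_{j=0}^nq^{-j}|\nabla^jH|$, so that $\|g\|_2\lesssim\|H\|_2$. The embedding $W^{n,1}\subset L^\infty$ gives $|H(z)|\lesssim q^n\int_{B(z,1/q)}g$. For $a\in B=B(0,3)$ choose measurably a direction $v(a)$ achieving at least half of the supremum $\Nik H(a)$. Let $\tau_a$ and $\tau'_a$ be the neighborhoods of $a+[0,n]v(a)$ of radii $1/q$ and $2/q$. Then $\Nik H(a)\lesssim q^{n-1}\int_{\tau_a}g$. By (\ref{periodic}) and the Cauchy--Schwarz inequality,
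\[
\|\Nik H\|_1\lesssim q^{n-1}\int_B\int_{\tau_a}g\,\,da\lesssim q^{n-1}\|g\|_2\Bigl(\int_B\int_B\vol(\tau_a\cap\tau_b)\,db\,da\Bigr)^{1/2}.
\]
The set $\tau_a\cap\tau_b$ lies within $1/q$ of the interval in which $b+[0,n]v(b)$ meets the convex set $\tau'_a$. So its volume is at most $Cq^{1-n}(\Nik\One_{\tau'_a}(b)+1/q)$. By (\ref{tube}) the double integral is at most $C\lambda_qq^{-n}$, which proves (\ref{Cordoba}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{averaging}]
Let $\bar Q$ be the mean of $Q$. By (\ref{transport}), $|\bar Q(\xi,\xi)|\le\|e_\xi\|_1$, so $|\bar Q|\lesssim\eps$. Use a smooth dyadic partition of unity in frequency to write $Q=\bar Q+\sum_qQ_q$, where $q=1,2,4,\dots$ and $Q_q$ has frequencies $q/2\le|m|\le2q$. Decompose $W_\xi$ and $e_\xi$ in the same way. Each piece satisfies (\ref{transport}), and by (\ref{hyp}) and Bernstein's inequalities,
\be\label{pieces}
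\|Q_q\|_2+\Bigl(\int\|\nabla W_{\xi,q}\|_2^2\,d\sigma\Bigr)^{1/2}\lesssim\frac{\eps^{1/2}}{(1+qr)^n},\qquad\int\|e_{\xi,q}\|_1\,d\sigma\lesssim\frac{\eps}{(1+qr)^n}.
\ee
The constants do not depend on $\Lambda$, as they are $L^1$ norms of kernels on $\R^n$.

Fix $q$ and put
\[
\delta=\frac{r}{1+qr}\le\min(r,1/q).
\]
Fix a smooth even function $\chi\ge0$, not identically zero, supported in $(-1/2,1/2)$. For $\nu\in\Sph$ define the probability measure $d\sigma_\nu=c_\delta\,\chi(\nu\cdot\xi/\delta)\,d\sigma(\xi)$. The normalizing constant $c_\delta$ does not depend on $\nu$, and $c_\delta\lesssim1/\delta$. For a complex symmetric matrix $A$ let
\[
R_\nu A=\int A(\xi,\xi)\,\Pi_\xi\,d\sigma_\nu(\xi),\qquad\textrm{where}\quad\Pi_\xi=\tfrac{n^2-1}{2}\,\xi\otimes\xi-\tfrac{n-1}{2}\,I.
\]
Let $P$ be the orthogonal projection onto $\nu^\perp$. Under $\sigma_\nu$ the vector $\zeta=P\xi/|P\xi|$ is uniformly distributed on the unit sphere of $\nu^\perp$, and $|\xi-\zeta|\lesssim\delta$. The moments of this distribution are
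\[
\int A(\zeta,\zeta)\,d\sigma_\nu=\frac{\tr(PAP)}{n-1},\qquad\int A(\zeta,\zeta)\,\zeta\otimes\zeta\,d\sigma_\nu=\frac{2PAP+\tr(PAP)P}{n^2-1}.
\]
It follows that $P(R_\nu A)P=PAP+O(\delta|A|)$. Put $A'=A-R_\nu A$ and $y=2A'\nu-A'(\nu,\nu)\nu$. Then
\be\label{split}
A=R_\nu A+PA'P+\tfrac12(\nu\otimes y+y\otimes\nu),\qquad|PA'P|\lesssim\delta|A|,\qquad|y|\lesssim|A|.
\ee

Apply (\ref{split}) to each Fourier coefficient $A=\widehat{Q_q}(m)$, with $\nu=m/|m|$. Let $V_q$ be the vector field with Fourier coefficients $y/(i|m|)$. It is real, since replacing $m$ by $-m$ replaces $y$ by $-\bar y$. Substituting (\ref{transport}) into $R_\nu A$, one obtains
\[
Q_q-\nabla^sV_q=H'_q+H''_q,
\]
where
\begin{align*}
\widehat{H'_q}(m)&=PA'P+\int i(m\cdot\xi)\,\widehat{W_{\xi,q}}(m)\,\Pi_\xi\,d\sigma_\nu,\\
\widehat{H''_q}(m)&=\int\widehat{e_{\xi,q}}(m)\,\Pi_\xi\,d\sigma_\nu.
\end{align*}

The term $H'_q$ is estimated in $L^2$. One has $|m\cdot\xi|\le\delta|m|$ on the support of $\sigma_\nu$, and $\sigma_\nu\le C\sigma/\delta$. By the Cauchy--Schwarz inequality,
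\[
|\widehat{H'_q}(m)|^2\lesssim\delta^2|\widehat{Q_q}(m)|^2+\delta\int|m|^2|\widehat{W_{\xi,q}}(m)|^2\,d\sigma.
\]
Summing over $m$ and using (\ref{pieces}) and (\ref{Cordoba}),
\be\label{H1}
\|\Nik H'_q\|_1\lesssim(1+qr)^{-n}\bigl(\lambda_qq^{n-2}\delta\eps\bigr)^{1/2}.
\ee

The term $H''_q$ is estimated in $L^1$. Fix a smooth function $\eta$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Let $k_\xi$ be the function on $\R^n$ whose Fourier transform is
\[
c_\delta\,\chi\Bigl(\frac{m\cdot\xi}{\delta|m|}\Bigr)\,\eta\Bigl(\frac{|m|}{q}\Bigr).
\]
Then $H''_q=\int\Pi_\xi\,(k_\xi*e_{\xi,q})\,d\sigma$, with convolution on $\R^n$. Write $m=\delta q\,m_1\xi+q\,m'$ with $m'\perp\xi$. In these variables the symbol is $c_\delta\,\chi(m_1/s)\eta(s)$, where $s=(\delta^2m_1^2+|m'|^2)^{1/2}$. After division by $c_\delta$, its support and its derivatives of each order are bounded independently of $\delta$ and $q$. Hence
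\[
|k_\xi(z)|\lesssim q^n\bigl(1+\delta q|z\cdot\xi|+q|z^\perp|\bigr)^{-n-1},
\]
where $z^\perp$ is the component of $z$ normal to $\xi$.

Tile $\R^n$ by boxes of size $1\times q^{-1}\times\dots\times q^{-1}$ with the first side parallel to $\xi$. Because $\delta q\le1$, the bound on $|k_\xi|$ varies by a bounded factor on each box, and its integral over $\R^n$ is $C/\delta$. So the sum over the boxes of $\sup|k_\xi|$ is at most $Cq^{n-1}/\delta$. Each box lies in a tube as in (\ref{tube}), and therefore $\int_{\R^n}\Nik k_\xi\lesssim\lambda_qq^{n-2}/\delta$. Since $\Nik(k*e)\le(\Nik k)*|e|$, (\ref{pieces}) gives
\be\label{H2}
\|\Nik H''_q\|_1\lesssim(1+qr)^{-n}\lambda_qq^{n-2}\eps/\delta.
\ee

Inserting $\eps=r^{n+1}$ and the value of $\delta$ into (\ref{H1}) and (\ref{H2}),
\[
\|\Nik(Q_q-\nabla^sV_q)\|_1\lesssim\lambda_q\,r^2\min\bigl\{(qr)^{(n-2)/2},(qr)^{-1}\bigr\}.
\]
The sum over dyadic $q$ is at most $Cr^2$ if $n\ge3$, and at most $Cr^2(1+\log(1/r))^2$ if $n=2$. In both cases it is at most $C\alpha(\eps)$.

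It remains to estimate $V=\sum_qV_q$. One has $|m||\widehat{V_q}(m)|\lesssim|\widehat{Q_q}(m)|$, and $V_q$ has at most $Cq^n$ frequencies. So by (\ref{pieces}),
\[
\|V_q\|_2\lesssim q^{-1}\eps^{1/2},\qquad\|V_q\|_\infty+\|\nabla V_q\|_\infty\lesssim q^{n/2}(1+qr)^{-n}\eps^{1/2}.
\]
The series converges in $C^1$, and $r^{-n/2}\eps^{1/2}=r^{1/2}$. This proves (\ref{V}).
\end{proof}

\section{Almost Rigidity Theorem}

In this section the main estimate is proven. Recall that $\alpha(\eps)$ was defined in (\ref{alpha}).

\begin{thm}\label{main}
Let $M$ be a generalized torus of dimension $n\ge2$ with $\Omega(M)\le1+\eps$, where $0<\eps\le1/2$. Let $\T$ be its John torus. Then
\[
\vol(\T)\le\vol(M)\le(1+\eps)\vol(\T),\qquad\diam(\T)\le\sqrt n\diam(M),
\]
and
\[
\dF(M,\T)\le C_n\,\alpha(\eps)\,\bigl(1+\diam(\T)\bigr)\vol(M).
\]
\end{thm}

It is a consequence of the following scale invariant statement.

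\begin{thm}\label{distortion}
Under the same hypotheses let $D=\diam(\T)$. There are a map $\Phi:M\to\T$ of degree one with $\Lip(\Phi)\le2\sqrt n$ and a measurable function $\theta:M\to[0,\infty]$ such that
\be\label{dist1}
|d_M(x,y)-d_\T(\Phi(x),\Phi(y))|\le\theta(x)+\theta(y)\qquad\forall x,y\in M
\ee
and
\be\label{dist2}
\int_M\min(\theta,D)\le C_n\,\alpha(\eps)\,D\vol(M).
\ee
When $n\ge3$, any Burago--Ivanov map may be used as $\Phi$.
\end{thm}

\begin{rmrk}
For $0<t<1$, the map $\Phi$ distorts distances by at most $2tD$ on the set $\{\theta\le tD\}$, which omits at most a fraction $C_n\alpha(\eps)/t$ of the volume. These are the distances of $M$ itself, along paths which may leave that set. The statement remains informative however thin the torus is.
\end{rmrk}

\begin{proof}[Proof of Theorem~\ref{distortion}]
Rescale so that $D=1$ and fix a Burago--Ivanov map $F$. One may assume that $\eps$ is smaller than a dimensional constant, since otherwise $\Phi=F$ and $\theta\equiv\infty$ will do. In the notation of Sections~\ref{sect-defect} and~\ref{sect-line} let
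\[
Q=[S]_r,\qquad W_\xi=[w_\xi J]_r,\qquad e_\xi=[S(\xi,\xi)-dw_\xi(X_\xi)]_r.
\]
By (\ref{moving}), $v\cdot\nabla W_\xi=[dw_\xi(X_v)]_r$ for all $v$, so (\ref{transport}) holds. The bounds (\ref{hyp}) follow from (\ref{smoothing}) and Proposition~\ref{defect}. Let $V$ be the vector field of Proposition~\ref{averaging} and define
\[
\hat\Phi=\hat F+V\circ\hat F.
\]
As $\eps$ is small, $\|V\|_\infty\le1/2$ and $\|\nabla V\|_\infty\le1/2$. So $\hat\Phi$ descends to a map $\Phi:M\to\T$ of degree one with $\Lip(\Phi)\le2\sqrt n$.

Take $x,y,a,b,\ell,v$ as in Proposition~\ref{line}. Put $H=Q-\nabla^sV$ and $\Delta=V(b)-V(a)$. Then
\[
\Bigl|\int_0^\ell Q(a+tv)(v,v)\,dt-v\cdot\Delta\Bigr|\le\Nik H(a).
\]
Since $\hat\Phi(y)-\hat\Phi(x)=\ell v+\Delta$ and $|\Delta|\lesssim r^{1/2}\ell$,
\[
0\le|\hat\Phi(y)-\hat\Phi(x)|-\ell-v\cdot\Delta\le\frac{|\Delta|^2}{2\ell}\lesssim r^{1/2}\bigl(|V(a)|+|V(b)|\bigr).
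\]
Let $\Theta=\Theta_1+\Nik H+Cr^{1/2}|V|$. Then $\|\Theta\|_1\lesssim\alpha(\eps)$, because $r^{1/2}\eps^{1/2}\le r^2$. By Proposition~\ref{line},
\be\label{upstairs}
\Bigl|\,\hat d(x,y)-|\hat\Phi(x)-\hat\Phi(y)|\,\Bigr|\le\Theta(\hat F(x))+\Theta(\hat F(y))
\ee
for all good $x,y\in\hat M$ with $|\hat F(x)-\hat F(y)|\le n$. (Good points with the same image are equal.)

Define $\theta=\Theta\circ F$ at the good points of $M$ and $\theta=\infty$ elsewhere. The map $F$ is injective on the good points. So Lemma~\ref{good} and the area formula give
\[
\Av(\min(\theta,1))\le3\eps+\Av(1-J)+\|\Theta\|_1\lesssim\alpha(\eps),
\]
which is (\ref{dist2}).

To prove (\ref{dist1}), let $x,y\in M$ be good and write $d_\T$ for $d_\T(\Phi(x),\Phi(y))\le1$. Choose lifts whose images under $\hat\Phi$ are $d_\T$ apart. Their images under $\hat F$ are at most $2$ apart, so (\ref{upstairs}) gives $d_M(x,y)\le d_\T+\theta(x)+\theta(y)$. The opposite bound is trivial if $d_M(x,y)\ge1$. Otherwise choose lifts which are $d_M(x,y)$ apart. Their images under $\hat F$ are at most $\sqrt n$ apart, so (\ref{upstairs}) gives $d_\T\le d_M(x,y)+\theta(x)+\theta(y)$.

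If $n\ge3$, then $\|V\|_1\lesssim\eps^{1/2}\le r^2$. So one may replace $\Phi$ by $F$ and $\Theta$ by $\Theta+|V|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The volume and diameter bounds were noted after Definition~\ref{BImap}. Since $\min(\theta,1)\le\max(1,1/D)\min(\theta,D)$, the last estimate follows from Theorem~\ref{distortion} and Lemma~\ref{filling}.
\end{proof}

\section{Limits of Tori with Almost Euclidean Volume Growth}

In this section Gromov's question is answered. As $\Omega$ is scale invariant, some normalization is needed, and an upper bound on volume suffices.

\begin{thm}\label{limits}
Let $M_j$ be generalized tori of dimension $n\ge2$ with $\Omega(M_j)\to1$ and $\vol(M_j)\le V_0$. If $\inf_j\stsys(M_j)>0$, then there are a subsequence and a flat torus $\T_\infty$ such that
\[
M_j\Fto\T_\infty\qquad\textrm{and}\qquad\vol(M_j)\to\vol(\T_\infty).
\]
If $\stsys(M_j)\to0$, then $M_j\Fto\mathbf 0$.
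\end{thm}

\begin{proof}
Let $\T_j=\R^n/\Lambda_j$ be the John tori, and take $0<\eps_j\to0$ with $\Omega(M_j)\le1+\eps_j$. The shortest nonzero vector of $\Lambda_j$ has length between $\stsys(M_j)$ and $\sqrt n\stsys(M_j)$. Recall Mahler's criterion: a set of lattices is precompact if and only if their covolumes are bounded above and their shortest vectors are bounded below.

In the first case a subsequence of $\Lambda_j$ converges to a lattice $\Lambda_\infty$. Then $\diam(\T_j)$ is bounded, and $\dF(M_j,\T_j)\to0$ by Theorem~\ref{main}. Lemma~\ref{filling}, applied to linear maps tending to the identity, shows that $\T_j\Fto\T_\infty=\R^n/\Lambda_\infty$. The volumes converge by Theorem~\ref{main}.

In the second case it is enough to show that every subsequence has a further subsequence converging to $\mathbf 0$. This is clear if the volumes tend to zero, so assume they are bounded below. The $\Lambda_j$ have no convergent subsequence, so neither do their dual lattices. By Mahler's criterion there are nonzero frequencies $m_j\to0$. If $F_j$ is a Burago--Ivanov map, then $x\mapsto m_j\cdot F_j(x)/|m_j|$ is a $\sqrt n$-Lipschitz map from $M_j$ to a circle of length $\ell_j=2\pi/|m_j|\to\infty$.

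Fix a large $j$ and divide this circle into consecutive arcs of length between $1$ and $2$. Let $v_i$ be the volume of the preimage of the $i$th arc. Then $\sum v_i\le V_0$, and integrating $1=J+(1-J)$ gives
\[
v_i\le\beta_j:=(2/\ell_j+\eps_j)V_0.
\]
By the slicing theorem \cite[Theorems 5.6 and 5.7]{AK}, the $i$th arc contains a point over which the slice of $\cur{M_j}$ is an integral current of mass at most $Cv_i$. These points cut $\cur{M_j}$ into integral currents $R_i$ with $\mass(R_i)+\mass(\partial R_i)\lesssim v_i+v_{i+1}$.

Embed $M_j$ isometrically in $\ell^\infty$. By Theorem~\ref{isop} choose $A_i$ with $\partial A_i=\partial R_i$, and then $B_i$ with $\partial B_i=R_i-A_i$. Once $\beta_j\le1$, one has $\mass(A_i)+\mass(B_i)\lesssim(v_i+v_{i+1})^{1+1/n}$. Summing over $i$,
\[
\dF(M_j,\mathbf 0)\lesssim\beta_j^{1/n}V_0\to0.\qedhere
\]
\end{proof}

\section{Example with the Optimal Exponent}

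In this section it is shown that the exponent in Theorem~\ref{main} cannot be improved, even for conformal metrics uniformly close to a fixed flat metric, and even if any flat manifold is allowed as the model.

\begin{example}\label{sharp}
For every $n\ge2$ and $0<r<1/20$ there is a Riemannian $n$-torus $M_r$, with volume and diameter bounded independently of $r$, such that
\[
\Omega(M_r)\le1+Cr^{n+1}\qquad\textrm{and}\qquad\dF(M_r,N)\ge r^2/C
\]
for every closed flat $n$-manifold $N$.
\end{example}

\begin{proof}
Let $g_0$ be the flat metric on $\R^n/(10\Z)^n$. Fix a smooth $\beta:\R^n\to[0,1]$ which is $1$ on $B(0,2)$ and is supported in $B(0,3)$. Let $M_r$ carry the metric $g$ which is $(1+r\beta(x/r))^2g_0$ on $B(0,1)$ and $g_0$ elsewhere. As $g\ge g_0$, its stable norm is at least that of $g_0$, so
\[
\Omega(M_r)\le\vol(M_r)/10^n\le1+Cr^{n+1}.
\]

The lower bound uses a four point inequality (compare \cite{LP}). For points $p,x_1,x_2,x_3$ of a metric space let
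\[
\Xi=\sum_{i<j}d(x_i,x_j)^2-3\sum_id(p,x_i)^2.
\]
In $\R^n$ one has $\Xi=-|\sum(x_i-p)|^2$. Hence $\Xi\le0$ in $N$, as one sees by lifting each $x_i$ to a point of $\R^n$ nearest to a lift of $p$.

For $t\in[1/4,1/2]$ and orthonormal vectors $v_1,v_2$, consider in $M_r$ the points
\[
x_1=tv_1,\qquad x_2=-tv_1,\qquad x_3=3tv_2,\qquad p=tv_2.
\]
For $g_0$ they have $\Xi=0$. Five of the six segments between them miss $B(0,3r)$, so those five distances are the same for $g$. A shortest path from $x_1$ to $x_2$ stays in $B(0,2)$. If it enters $B(0,r)$, it has Euclidean length at least $2r$ inside $B(0,2r)$, so its $g$-length is at least $2t+2r^2$. If not, it crosses $v_1^\perp$ at distance at least $r$ from $0$, so its length is at least $2\sqrt{t^2+r^2}\ge2t+r^2$. Therefore $\Xi\ge r^2$ in $M_r$.

Now suppose that $M_r$ and $N$ lie isometrically in $Z$ and $\cur{M_r}-\cur{N}=A+\partial B$. Let $\rho=\min(1,d_Z(\cdot,N))$. Moving the four points to nearest points of $N$, where $\Xi\le0$, shows that
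\[
r^2\lesssim\rho(p)+\rho(x_1)+\rho(x_2)+\rho(x_3).
\]
(This is trivial if one of the four values is $1$.) Average over $t$ and over the pair $v_1,v_2$. Each of the four points is distributed with bounded density in $B(0,2)$, so
\be\label{rho}
r^2\lesssim\int_{B(0,2)}\rho\,dx.
\ee

Fix smooth functions $f,\pi_1,\dots,\pi_n$ on the torus, independent of $r$, such that $f=\beta$ and $\pi_i$ is the $i$th coordinate on $B(0,4)$, and $f=0$ elsewhere. They are uniformly Lipschitz for $g$. Extend them to $Z$ with the same Lipschitz constants, keeping $0\le f\le1$. Since $f\rho$ vanishes on $N$, (\ref{mass}) gives
\[
\int_{B(0,2)}\rho\,dx\le(A+\partial B)(f\rho,\pi_1,\dots,\pi_n)\lesssim\mass(A)+\mass(B).
\]
Together with (\ref{rho}) this proves the lower bound.
\end{proof}

\section{Further Applications}

In this section the hypotheses of Theorem~\ref{main} are relaxed in two ways. The first concerns the topology.

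\begin{thm}\label{aspherical}
Let $M$ be a closed oriented aspherical Riemannian manifold of dimension $n\ge2$. Suppose that balls in its universal cover satisfy
\[
\limsup_{R\to\infty}\frac{\vol(B(o,R))}{\omega_nR^n}\le1+\eps,\qquad0<\eps\le1/2.
\]
Then $M$ is homotopy equivalent to a closed flat manifold $N$ such that $\vol(N)\le\vol(M)\le(1+\eps)\vol(N)$ and
\[
\dF(M,N)\le C_n\,\alpha(\eps)\bigl(1+\diam(M)\bigr)\vol(M).
\]
\end{thm}

\begin{proof}
The group $\Gamma=\pi_1(M)$ is torsion free and has polynomial growth of degree at most $n$. By Gromov's theorem \cite{Gr-poly} it has a nilpotent subgroup of finite index. Let $d_i$ be the ranks of the successive quotients of the lower central series of this subgroup. Its cohomological dimension is $\sum d_i=n$, and its growth degree is $\sum i\,d_i\le n$ \cite{Bass}. So its commutator subgroup is finite, hence trivial.

Thus $\Gamma$ is torsion free and virtually $\Z^n$. By the theory of Bieberbach groups \cite{Cha}, it acts freely, properly and cocompactly on $\R^n$ by affine maps, and its translations form a normal subgroup $\Lambda$ of index at most $C$. If $n=2$, then $M$ is a torus and Theorem~\ref{main} applies. So assume $n\ge3$.

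The cover $M'$ of $M$ with fundamental group $\Lambda$ is homotopy equivalent to $\R^n/\Lambda$. So it is a generalized torus with $\Omega(M')\le1+\eps$. Its volume and diameter are at most $C$ times those of $M$. The linear parts of $\Gamma$ act on $\Lambda$ by conjugation, so they preserve the stable norm and hence its John ellipsoid. Therefore $N=\R^n/\Gamma$ is a flat manifold covered by the John torus $\T$ of $M'$, with $\vol(M)/\vol(N)=\vol(M')/\vol(\T)$.

Given a Burago--Ivanov map of $M'$, average the maps $\gamma^{-1}\circ\hat F\circ\gamma$ over the cosets of $\Lambda$ in $\Gamma$. The conditions of Definition~\ref{BImap} are convex, so the result is again a Burago--Ivanov map, and it commutes with $\Gamma$. It descends to a homotopy equivalence $M\to N$ of degree one.

By Theorem~\ref{distortion}, the equivariant map $M'\to\T$ satisfies (\ref{dist1}) and (\ref{dist2}) for some function $\theta'$. Distances in $M$ and in $N$ are minima of distances between lifts. So the map $M\to N$ satisfies (\ref{theta}), with $\theta(x)$ the maximum of $\theta'$ over the lifts of $x$. Since $\int_M\min(\theta,1)\le\int_{M'}\min(\theta',1)$, Lemma~\ref{filling} completes the proof.
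\end{proof}

The second extension replaces the limit (\ref{Omega}) by one ball.

\begin{thm}\label{one-ball}
For every $v_0>0$ there is $R_0=R_0(n,v_0)$ with the following property. Let $M$ be a generalized torus with $\diam(M)\le1$ and $\vol(M)\ge v_0$. Suppose that one ball in $\hat M$ satisfies
\[
\vol(B(o,R))\le(1+\eps)\,\omega_nR^n,\qquad\textrm{where }\eps\ge0\textrm{ and }\eps+R_0/R\le1/2.
\]
Then $\Omega(M)\le1+\eps+R_0/R$, and so $\dF(M,\T)\le C_n\,\alpha(\eps+R_0/R)\vol(M)$.
\end{thm}

\begin{proof}
Constants here may depend on $v_0$. Let $\Sigma=\{k\in\Lambda:\hat d(o,o+k)\le3\}$. Subdividing a geodesic shows that each $k\in\Lambda$ is a sum of at most $\hat d(o,o+k)+1$ elements of $\Sigma$. Choose $k_1,\dots,k_n\in\Sigma$ with $|\det(k_1,\dots,k_n)|$ maximal, and let $\Lambda_0$ be the lattice they generate, of index $I$ in $\Lambda$.

Let $j=\lfloor(R-2)/(3n+3)\rfloor$. Sums of at most $j$ elements of $\Sigma$ meet at least $\min(I,j)$ cosets of $\Lambda_0$. Adding the vectors $\sum a_ik_i$ with integers $0\le a_i<j$, one finds $\min(I,j)\,j^n$ disjoint fundamental domains in $B(o,R)$. Hence $\min(I,j)\le C$, and so $I\le C$ if $R_0$ is large.

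By Cramer's rule, every element of $\Sigma$ has coordinates in $[-1,1]$ in the basis $k_i$. So for all $s>0$,
\[
\#\{k:\hat d(o,o+k)<s\}\le I\,(2s+3)^n.
\]
Cerocchi and Sambusetti \cite{CS}, making a theorem of Burago quantitative, proved that $|\hat d(o,o+k)-\|k\||$ is bounded in terms of $n$ and of upper bounds for $\diam(M)$ and for $\lim_{s\to\infty}s^{-n}\#\{k:\hat d(o,o+k)<s\}$. Therefore $\hat d(o,o+k)\le\|k\|+C$.

It follows that $B(o,R)$ contains a fundamental domain for each lattice point of $(R-C)K$. The Voronoi cells of $\Lambda$ have radius at most $\sqrt n$, so the cells of these points cover $(R-C-\sqrt n)K$. By (\ref{product}),
\[
\vol(B(o,R))\ge\Omega(M)\,\omega_n(R-C-\sqrt n)^n.
\]
This gives the bound on $\Omega(M)$ once $R_0$ is large, and Theorem~\ref{main} gives the rest.
\end{proof}

\begin{rmrk}
When $n=2$, there is a gap of $\log^2(1/\eps)$ between Theorem~\ref{main} and Example~\ref{sharp}. One logarithm comes from Lemma~\ref{tubes} and the other from the sum over scales in Proposition~\ref{averaging}. It is not known whether some logarithmic factor is necessary.
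\end{rmrk}

\end{document}
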